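\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corintro}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\tp}{\mathrm{top}}

\title{The topological rational slice genus is stable commutator length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hedden and Raoux defined the rational slice genus of a knot $K$ in a 3-manifold $Y$ and proposed a locally flat version of it. We compute that version for every rationally null-homologous knot in every closed oriented 3-manifold: it equals the stable commutator length of $K$ in $\pi_1(Y)$. For a link, the optimal values can be approached by disjoint surfaces exactly when the linking numbers vanish. There is no hypothesis on the fundamental group. The proof confines Freedman's theory to a nested sequence of regions, each of which has abelian image in the fundamental group of the next.

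It follows that the topological rational slice genus depends only on the homotopy class of the knot. It vanishes for all knots in lens spaces, where the smooth invariant is unbounded. In a hyperbolic manifold it vanishes only for null-homotopic knots.
\end{abstract}

\maketitle

\section{Introduction}

Every minimal genus problem has a homotopy theoretic counterpart, in which embeddings are replaced by arbitrary maps. For homology classes in a 3-manifold, Gabai proved that the two problems have the same answer \cite[Corollary 6.18]{Ga}. For knots they do not. The rational genus $\|K\|_Y$ of Calegari and Gordon \cite{CG} measures embedded surfaces in $Y$ whose boundary wraps some number of times around $K$. It is sensitive to knotting. Its homotopy theoretic counterpart is the stable commutator length $\scl(K)$ of the conjugacy class of $K$ in $\pi_1(Y)$.

Hedden and Raoux \cite{HR} introduced an invariant lying between these two, the rational slice genus $\|K\|_{Y\times[0,1]}$, by allowing the surfaces to enter $Y\times[0,1]$. They bounded it from below using Heegaard Floer homology, and deduced that it equals $\|K\|_Y$ for Floer simple knots. They also suggested the following variant.

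\begin{defn}\label{def:main}
Let $K$ be an oriented, rationally null-homologous knot in a closed, connected, oriented 3-manifold $Y$. A \emph{locally flat rational slice surface} of degree $p$ for $K$ is a map $F\to Y\times[0,1]$ of a compact oriented surface without closed components, with two properties. On $\Int F$ it is a locally flat embedding into $Y\times(0,1)$. On $\partial F$ it is an orientation preserving $p$-fold covering of $K\times\{1\}$. The \emph{topological rational slice genus} is
\[
\|K\|^{\tp}_{Y\times[0,1]}=\inf_{F,\,p}\frac{\chi^-(F)}{2p},
\]
where $\chi^-$ is the sum of $\max\{-\chi,0\}$ over the components.
\end{defn}

The four invariants satisfy
\begin{equation}\label{eq:chain}
\scl(K)\le\|K\|^{\tp}_{Y\times[0,1]}\le\|K\|_{Y\times[0,1]}\le\|K\|_Y .
\end{equation}
Hedden and Raoux observed that the topological invariant of the trefoil is zero, by a theorem of Feller, Miller and Pinz\'on-Caicedo on cables \cite{FMP}. That theorem gives zero for every knot in $S^3$. It rests on Freedman's disk embedding theorem for the group $\Z$.

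Most 3-manifold groups contain a non-abelian free group. Freedman's theorem does not cover such groups, and a recent preprint \cite{O} announces that it is false for them. Our main result holds for all $Y$ nonetheless.

\begin{thm}\label{thm:main}
Every rationally null-homologous knot $K\subset Y$ satisfies
\[
\|K\|^{\tp}_{Y\times[0,1]}=\scl(K).
\]
\end{thm}

For a link one can also ask that the surfaces bounded by different components be disjoint. Linking numbers obstruct this. When they vanish, disjointness costs nothing.

\begin{thm}\label{thm:links}
Let $K_1,\dots,K_m\subset Y$ be disjoint rationally null-homologous knots. The following are equivalent.
\begin{enumerate}
\item $\lk_\Q(K_i,K_l)=0$ for all $i\ne l$.
\item For every $\varepsilon>0$, the $K_i$ have pairwise disjoint locally flat rational slice surfaces $F_i$, of degrees $p_i$, with $\chi^-(F_i)/2p_i<\scl(K_i)+\varepsilon$.
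\end{enumerate}
\end{thm}

Both theorems follow from an embedding theorem that holds in any 4-manifold.

\begin{thm}\label{thm:embed}
Let $X$ be a compact, connected, oriented, smooth 4-manifold whose fundamental group is generated by $r$ elements. For $1\le i\le m$ let $f_i\colon(\Sigma_i,\partial\Sigma_i)\to(X,\partial X)$ be a map of a compact, connected, oriented surface with non-empty boundary. Suppose that the $f_i$ embed the boundaries as disjoint smooth links $L_i\subset\partial X$, and that the integer intersection numbers $f_i\cdot f_l$ vanish for $i\neq l$.

Then there are framings of the $L_i$ and a constant $C$ with the following property. For every $N\ge1$ there are disjoint, connected, oriented, locally flat surfaces $F_i\subset X$ such that $\partial F_i$ consists of $N$ parallel copies of $L_i$ and
\[
-\chi(F_i)\le N\bigl(-\chi(\Sigma_i)+4r+2m+4\bigr)+C .
\]
\end{thm}

The constant $C$ depends on the maps but not on $N$. The term $4r+2m+4$ does not depend on the maps. To prove Theorem \ref{thm:main} we begin with a singular surface of large degree, which makes the second error negligible, and then let $N$ grow.

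We prove Theorem \ref{thm:embed} in three steps. The first embeds the surfaces in $X\#k(S^2\times S^2)$ for some $k$, at a cost in genus that is independent of the number of double points. The second engulfs the new summands in regions $U_0\subset U_1\subset U_2\subset U_3$. Each region meets each surface in a single disk, and each inclusion is trivial on fundamental groups. This is possible once every surface carries all of $\pi_1(X)$. In the third step we take $N$ parallel copies of the surfaces and add tubes that make the meridians central in the surface complement in each $U_j$. The complement in one region then has abelian image in the complement in the next, and this is enough to remove the summands.

\subsection{Applications}
By Theorem \ref{thm:main}, homotopic knots have the same topological rational slice genus. This is in sharp contrast with the results of \cite{HR}.

\begin{corintro}\label{cor:lens}
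If $\pi_1(Y)$ is amenable, then $\|K\|^{\tp}_{Y\times[0,1]}=0$ for every rationally null-homologous knot $K\subset Y$. In particular, the simple knot of order two in $L(2n,1)$ has topological rational slice genus zero, while its smooth rational slice genus is at least $(n-2)/4$.
\end{corintro}

Following Turaev \cite{Tu}, Hedden and Raoux minimize twice the rational slice genus over the knots in a torsion class $h\in H_1(Y;\Z)$. Write $\Theta^{\tp}_{Y\times[0,1]}(h)$ for the locally flat version of this function.

\begin{corintro}\label{cor:turaev}
$\Theta^{\tp}_{Y\times[0,1]}(h)=2\inf\{\scl(\gamma):\gamma\in\pi_1(Y),\ [\gamma]=h\}$. If $Y$ is hyperbolic, there is $\delta>0$ such that $\|K\|^{\tp}_{Y\times[0,1]}$ is zero when $K$ is null-homotopic and is at least $\delta$ otherwise.
\end{corintro}

They also ask whether the rational slice genus is always a rational number. In the topological category, Theorem \ref{thm:main} identifies this with the rationality problem for $\scl$ in 3-manifold groups. Definition \ref{def:main} makes sense for a knot in the boundary of any 4-manifold $X$, and in that generality the answer is no.

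\begin{corintro}\label{cor:values}
In a connected sum of copies of $S^1\times S^2$, the topological rational slice genus is rational and computable. There are a compact smooth 4-manifold $X$ and a knot $K\subset\partial X$ for which $\|K\|^{\tp}_X$ is transcendental.
\end{corintro}

Homotopy invariance has a direct geometric form, which applies to knots of infinite order as well.

\begin{corintro}\label{cor:cobordism}
Let $K$ and $J$ be freely homotopic knots in $Y$, and let $\varepsilon>0$. For some $p$ there are closed $p$-braids about $K$ and about $J$ that cobound a connected locally flat surface $F\subset Y\times[0,1]$ with $-\chi(F)<\varepsilon p$.
\end{corintro}

\subsection{Related work}
The idea that cabling need not increase the topological genus comes from \cite{FMP}; McCoy gave another proof of their theorem \cite{Mc}. Embedding a surface after stabilization and then removing the summands from its complement is the strategy of Lee and Wilczy\'nski in the simply connected case \cite{LW}. Our stable embedding uses the Norman trick \cite{No}. The form of the disk embedding theorem that we need, in which only the image of a fundamental group is required to be good, is taken from Cha and Powell \cite{ChP}. The new ingredients are the regions $U_j$ and their use together with parallel copies.

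In the smooth category, lower bounds for surfaces with boundary parallel to the rational longitude were obtained by Wu and Yang \cite{WY}; see also \cite{PWY}. Our surfaces are not smooth in general, and we do not settle the questions in \cite{HR} about the smooth invariant.

\subsection{Outline}
Section \ref{sec:background} collects background and derives the required form of the disk embedding theorem. Section \ref{sec:stable} constructs the stable embeddings. Section \ref{sec:destab} removes the stabilizations and proves Theorem \ref{thm:embed}. Theorems \ref{thm:main} and \ref{thm:links} are proved in Section \ref{sec:main}, and the corollaries in Section \ref{sec:apps}.

\section{Background}\label{sec:background}

All manifolds are oriented. All constructions are smooth until the disk embedding theorem is applied. We write $\lambda$ and $\mu$ for the equivariant intersection and self-intersection numbers, with $\lambda$ linear in the first variable. A generically immersed sphere $f$ with normal Euler number $e(f)$ satisfies
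\begin{equation}\label{eq:wall}
\lambda(f,f)=\mu(f)+\overline{\mu(f)}+e(f).
\end{equation}
We write $H$ for the block sum of $k$ copies of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\subsection{Stable commutator length}
Let $\gamma$ be an element of a group $\pi$ whose class in $H_1(\pi;\Z)$ has finite order. For $d$ a multiple of that order, $\cl(\gamma^d)$ is the least number of commutators whose product is $\gamma^d$. Equivalently, it is the least genus of a singular surface with one boundary component, representing $\gamma^d$. By definition $\scl(\gamma)=\lim\cl(\gamma^d)/d$, the limit being taken over such $d$.

The number $\scl(\gamma)$ is also the infimum of $\chi^-(F)/2p$ over all singular surfaces whose boundary wraps $p$ times around $\gamma$ \cite[Proposition 2.10]{Ca}. This gives the first inequality in \eqref{eq:chain}.

\subsection{Arcs and tubes}\label{sec:tubes}
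We will need embedded arcs in prescribed homotopy classes.

\begin{lemma}\label{lem:arcs}
Let $S$ be a connected surface and $Z\subset\Int S$ a finite disjoint union of compact contractible subcomplexes. Let $\alpha\subset\Int S$ be an embedded arc that meets $Z$ at most in its initial point. Then every homotopy class of paths in $S$ with the same endpoints contains such an arc.
\end{lemma}

\begin{proof}
Let $z$ be the terminal point of $\alpha$. Every element of $\pi_1(S,z)$ is represented by a loop $\omega$ that avoids $Z$ and the initial point of $\alpha$. Drag $z$ once around $\omega$ by an isotopy supported near $\omega$. This carries $\alpha$ to an arc of the required kind, homotopic in $S$ to $\alpha\omega$.
\end{proof}

Let $F$ be a properly embedded surface in a 4-manifold $U$, and let $\alpha$ be an arc meeting $F$ only in its endpoints. Thicken $\alpha$ to a solid tube $\alpha\times D^2$ meeting $F$ in $\partial\alpha\times D^2$, and replace these two disks by $\alpha\times S^1$. We always choose the thickening so that the orientation of $F$ extends. This operation is \emph{adding a tube}. It lowers $\chi$ by two and preserves the homology class. We use two standard facts.

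\begin{enumerate}
\item[(T1)] Adding a tube changes $\pi_1(U\setminus F)$ by imposing one relation, which identifies the oriented meridians at the two ends of $\alpha$, compared along $\alpha$. This follows from van Kampen's theorem; see \cite{Bo}.
\item[(T2)] A \emph{trivial tube} replaces an unknotted disk in a small 4-ball by an unknotted punctured torus. It does not change $\pi_1(U\setminus F)$. The complement of the punctured torus in the ball has fundamental group $\Z=\langle t\rangle$, generated by a meridian. It contains classes $a,b\in\pi_2$ with $\lambda(a,a)=\lambda(b,b)=0$ and $\lambda(b,a)=t-1$ \cite[Section 6]{CoP}.
\end{enumerate}

If $\pi_1(U)$ has $r$ generators, then adding $r$ tubes along loops representing them makes a connected surface \emph{$\pi_1$-surjective}, meaning that its fundamental group maps onto $\pi_1(U)$. This applies to immersed surfaces too.

\subsection{Disk embedding with abelian image}
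We use the terminology of \cite{FQ} for capped gropes. A capped grope is \emph{properly immersed} if its only double points are between interiors of caps. Abelian groups are good \cite{FQ,FT}.

\begin{theorem}[Cha--Powell {\cite[Theorem 3.4]{ChP}}]\label{thm:CP}
Let $G^c$ be a properly immersed, framed, union-of-disks-like capped grope of height at least $1.5$ in a compact 4-manifold $M$, attached along $\partial M$. Let $G_1$ be its first stage and $\nu G^c$ a regular neighborhood. Suppose that the image of
\[
\pi_1(\nu G^c\setminus G_1)\longrightarrow\pi_1(M\setminus G_1)
\]
is a good group for every choice of basepoint. Then $M$ contains disjoint flat disks with the same framed boundary as $G^c$.
\end{theorem}

The following consequence is proved by the opening moves of the usual proof of the disk embedding theorem; compare \cite[Chapter 5]{FQ} and \cite[Section 1.2]{PRT}. We go through them to show that they take place in the smaller manifold.

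\begin{prop}\label{prop:DET}
Let $M_1$ be a smooth 4-manifold without boundary and $M_0\subset M_1$ a connected open subset such that $\pi_1(M_0)\to\pi_1(M_1)$ has abelian image. Suppose that $e_1,\dots,e_{2k}\in\pi_2(M_0)$ satisfy $\lambda(e_u,e_v)=H_{uv}$ in $\Z[\pi_1(M_0)]$. Then $M_1$ contains $k$ disjoint topologically embedded copies of $S^2\times S^2\setminus\Int B^4$ with bicollared boundary.
\end{prop}

\begin{proof}
Since $M_0$ is oriented and $\lambda(e_u,e_u)=0$, equation \eqref{eq:wall} lets us represent the $e_u$ by framed generic immersions with $\mu=0$. For each hyperbolic pair, choose an intersection point contributing $+1$, and delete a small open ball around it from $M_0$ and $M_1$. The spheres become disks bounded by $k$ zero-framed Hopf links. These disks have vanishing intersection and self-intersection numbers. Parallel copies of the spheres form a family $g$ of framed algebraic duals. It suffices to find disjoint flat disks in $M_1$ with the same framed boundary, since their neighborhoods together with the deleted balls are the required submanifolds.

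We use two standard moves \cite[Chapters 1 and 2]{FQ}. By the geometric Casson lemma, algebraically cancelling intersections between two families of immersed disks or spheres can be removed by regular homotopies of both families. Second, suppose that a family of disks has vanishing intersection and self-intersection numbers. Pair its double points by framed Whitney disks and tube along one arc of each Whitney circle. The disks become disjoint embedded surfaces with the same framed boundary, capped by meridian disks and the Whitney disks. Preliminary finger moves ensure that every surface has positive genus.

Work in $M_0$. By the first move, make $g$ geometrically dual to the disks. By the second, convert the disks to a capped surface with body $G_1$. Tube all intersections of the interiors of the caps with $G_1$ into parallel copies of $g$. Here and below, tubes along $G_1$ follow arcs that avoid the attaching curves of the caps. The duals show that $\pi_1(M_0\setminus G_1)\cong\pi_1(M_0)$. The caps show that every loop in $G_1$ is null-homotopic in $M_0$.

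Push each intersection among the caps down to $G_1$, and tube the two resulting points into copies of $g$. The two copies have opposite signs and the same group element, so together they contribute nothing to any intersection number. The caps now have vanishing intersection and self-intersection numbers in $M_0\setminus G_1$. Apply the same procedure to $g$ at its intersections with the caps. This gives new framed geometric duals for $G_1$, still called $g$, whose intersection numbers with the caps vanish. By the first move, performed in $M_0\setminus G_1$, make $g$ disjoint from the caps.

Now apply the second move to the caps in $M_0\setminus G_1$. This produces second stage surfaces that are disjoint from $g$. Push the intersections of the new caps with the second stage down to $G_1$, and tube them into copies of $g$. The result is a properly immersed capped grope $G^c\subset M_0$ of height two, whose first stage has geometric duals $g$.

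Choose a compact connected submanifold $M'\subset M_0$ containing $\nu G^c$, the duals and the $k$ boundary spheres. Its fundamental group is finitely generated and has abelian image in $\pi_1(M_1)$. It therefore has abelian image in $\pi_1(M)$ for some compact connected $M$ with $M'\subset M\subset M_1$. The duals give $\pi_1(M\setminus G_1)\cong\pi_1(M)$. Theorem \ref{thm:CP} now provides the disks.
\end{proof}

\section{Embeddings after stabilization}\label{sec:stable}

Write $X_k=X\#k(S^2\times S^2)$. The \emph{standard spheres} in $X_k$ are the $2k$ factor spheres of the summands. Their intersection matrix is $H$.

\begin{prop}\label{prop:stable}
Under the hypotheses of Theorem \ref{thm:embed}, there are $k\geq0$ and disjoint, connected, smooth, properly embedded surfaces $S_i\subset X_k$ with $\partial S_i=L_i$ such that:
\begin{enumerate}
\item each $S_i$ is $\pi_1$-surjective;
\item each $S_i$ has algebraic intersection zero with each standard sphere;
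\item $-\chi(S_i)\le-\chi(\Sigma_i)+4r+2m+2$.
\end{enumerate}
\end{prop}

\begin{proof}
We remove the double points by adding many handles, and then compress all but a bounded number of these handles after stabilizing.

\smallskip
\emph{Removing the double points.}
Make the union of the $f_i$ a generic immersion. Add $r$ tubes to each surface to make it $\pi_1$-surjective, and add cusps until its signed number of self-intersections is zero. For all $i\le l$, the double points between $\Sigma_i$ and $\Sigma_l$ can now be divided into pairs of opposite sign.

For each pair choose arcs $\alpha\subset\Sigma_i$ and $\beta\subset\Sigma_l$ joining the preimages of its two points. By Lemma \ref{lem:arcs} and $\pi_1$-surjectivity, we can choose these one pair at a time so that all the arcs are disjoint and embedded, and each loop $f_i(\alpha)\cup f_l(\beta)$ is null-homotopic in $X$. Remove from $\Sigma_i$ small disks about the ends of $\alpha$, and glue in the normal circle bundle of $\Sigma_l$ over $\beta$.

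This produces disjoint, embedded, oriented surfaces $\Sigma_i'\subset X$. If $\Sigma_i$ receives $n_i$ handles in this way, then
\[
-\chi(\Sigma_i')=-\chi(\Sigma_i)+2r+2n_i,
\]
where $\Sigma_i$ is the original surface. Each handle carries a simple closed curve, formed from $\alpha$ and an arc parallel to $\beta$, which is null-homotopic in $X$. These $n_i$ curves are disjoint. The belt circles of the handles are dual to them, so their complement in $\Sigma_i'$ is connected.

\smallskip
\emph{Choosing the curves to compress.}
Trivialize the normal bundle of $\Sigma'=\bigcup\Sigma'_i$, and let $E$ be the exterior of $\Sigma'$. The trivialization pushes $\Sigma'$ into $\partial E$. For each of our curves $\gamma$, choose an immersed disk $D$ in $X$ that is bounded by the push-off of $\gamma$ and leaves $\partial E$ normally into $E$. The direction of the circle fibers of $\partial E$ is a normal vector field to $D$ along $\partial D$. Let $e(D)$ be the relative Euler number of this field, and put
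\[
o(\gamma,D)=\bigl(D\cdot\Sigma_1',\dots,D\cdot\Sigma_m',\ e(D)\bmod 2\bigr)\in\Z^m\times\Z/2 .
\]

Suppose that we slide a curve $\gamma_1$ over another curve $\gamma_2$ on the same surface. The new curve cobounds a pair of pants with $\gamma_1$ and $\gamma_2$. It bounds the disk obtained from $D_1$, $D_2$ and the push-off of that pair of pants. The fiber direction is a nowhere zero normal field on this push-off. So the new value of $o$ is $o(\gamma_1,D_1)\pm o(\gamma_2,D_2)$.

The complement of the curves is connected, and it remains so after a slide. Hence every such slide is possible, with either sign. Lift the values of $o$ to $\Z^{m+1}$ and use slides to perform row reduction. Afterwards $o=0$ for all but at most $m+1$ of the curves on each $\Sigma_i'$. Let $\gamma_1,\dots,\gamma_k$ be the curves with $o=0$, on all the surfaces together, and let $D_1,\dots,D_k$ be their disks, in general position.

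\smallskip
\emph{Compressing.}
Form $X_k$ by connected sums away from $\Sigma'$ and the disks. In the $u$th summand, the graph of a map $S^2\to S^2$ of degree $-e(D_u)/2$ has normal Euler number $-e(D_u)$ and meets $R_u=\{\mathrm{pt}\}\times S^2$ once. Take the connected sum of $D_u$ with this graph. Now $e(D_u)=0$. The framed embedded sphere $R_u$ meets $D_u$ once and misses $\Sigma'$ and the other disks.

Remove the double points among the disks by tubing into parallel copies of the $R_u$. This changes neither $e(D_u)$ nor $D_u\cdot\Sigma_i'$. Then remove each point of $D_u\cap\Sigma_i'$ by tubing $\Sigma_i'$ along $D_u$ into a parallel copy of $R_u$. This does not change the topological type of $\Sigma_i'$. It does not change its homology class either, because $D_u\cdot\Sigma_i'=0$.

The $D_u$ now give disjoint, embedded, correctly framed compressing disks for the $\gamma_u$. Compress along them. Each surface stays connected, and its value of $-\chi$ is at most $-\chi(\Sigma_i)+2r+2(m+1)$. Add $r$ more tubes to each to obtain a $\pi_1$-surjective surface $S_i$. This gives (1) and (3). Finally, $S_i$ is homologous rel boundary to the original $\Sigma_i'$, which misses the summands. This gives (2).
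\end{proof}

\section{Destabilizing parallel copies}\label{sec:destab}

Fix surfaces $S_i\subset X_k$ as in Proposition \ref{prop:stable}, and write $S=\bigcup S_i$.

\subsection{Engulfing the summands}
A \emph{block} is a submanifold of $\Int X_k$ that is ambient isotopic to the standard copy of $\#k(S^2\times S^2)\setminus\Int B^4$. A block is simply connected, its boundary is $S^3$, and replacing it by a ball gives back $X$.

\begin{lemma}\label{lem:engulf}
There are compact connected 4-dimensional submanifolds
\[
B_0\subset U_0\subset B_1\subset U_1\subset B_2\subset U_2\subset B_3\subset U_3\subset B_4
\]
of $\Int X_k$, each contained in the interior of the next and each with boundary transverse to $S$, such that:
\begin{enumerate}
\item each $B_j$ is a block, and $\Int B_0$ contains the standard spheres;
\item $S_i\cap U_j$ is a single disk for all $i$ and $j$.
\end{enumerate}
In particular, each map $\pi_1(U_j)\to\pi_1(U_{j+1})$ is trivial.
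\end{lemma}

\begin{proof}
We arrange inductively that $B_j$ meets each $S_i$ in a non-empty union of disjoint disks. Make $S$ transverse to the standard spheres. Join a point by arcs to each of the $k$ pairs of spheres and to each $S_i$, and let $B_0$ be a thin regular neighborhood of the resulting complex.

Suppose that $B_j$ is given. In each $S_i$ choose one disk of $S_i\cap B_j$, and join it to each of the others by an arc in $S_i\setminus\Int B_j$. Since $B_j$ is simply connected, each arc determines an element of $\pi_1(X_k)$. By Lemma \ref{lem:arcs} and the $\pi_1$-surjectivity of $S_i$, we can choose the arcs one at a time so that they are disjoint and embedded and all these elements are trivial. Attach thin 1-handles to $B_j$ along the arcs and add a collar. Call the result $U_j$. It meets $S_i$ in a tree of disks and bands, which is a disk.

The inclusion $X_k\setminus\Int B_j\subset X_k$ is an isomorphism on fundamental groups. So each arc is homotopic rel endpoints into $\partial B_j$ within $X_k\setminus\Int B_j$. Homotopic systems of arcs in a 4-manifold are isotopic, so our system is boundary parallel. The 1-handles are therefore cancelled by disjoint 2-handles embedded in $X_k\setminus\Int U_j$.

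By general position, the attaching circles of these 2-handles miss $S\cap\partial U_j$, and their cores are transverse to $S$. Attach thin copies of the 2-handles and add a collar. The result is a block $B_{j+1}$. It meets $S_i$ in a slightly enlarged copy of $S_i\cap U_j$, together with one small disk for each intersection of $S_i$ with a core.
\end{proof}

The blocks may meet $S$ in a great many disks. This will affect only the constant $C$.

\subsection{Making the meridians central}
Each $S_i$ has non-empty boundary, so its normal bundle is trivial. Choose disjoint thin tubular neighborhoods $S_i\times D^2$ that meet each $U_j$ in $(S_i\cap U_j)\times D^2$. They determine the framings of the $L_i$. Fix a basepoint in $\Int U_0$ outside these neighborhoods. For $0\le j\le 3$, fix a finite generating set $\Gamma_j$ for
\[
\pi_1\bigl(U_j\setminus(S\times\Int D^2)\bigr).
\]
None of the choices made so far depends on $N$.

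Now fix $N$, choose a set $Q$ of $N$ points in $\Int D^2$, and put $P_i=S_i\times Q$ and $P=\bigcup P_i$. Pick a fiber $D^2$ over a point of $S_i\cap\Int U_0$. Let $x_{i,1},\dots,x_{i,N}$ be a free basis of $\pi_1(D^2\setminus Q)$ consisting of oriented meridians, joined to the basepoint by one path in $U_0$. Write $x_i=x_{i,1}$. Since each $S_i\cap U_j$ is a disk, van Kampen's theorem shows that
\begin{equation}\label{eq:gens}
\pi_1(U_j\setminus P)\ \text{ is generated by $\Gamma_j$ and the $x_{i,n}$.}
\end{equation}

A \emph{tube on $P_i$ along $g$} is a tube with both feet in a small disk next to the meridian $x_i$, whose core represents the element $g$. By (T1) it imposes the relation $gx_ig^{-1}=x_i$. Add the following tubes to each $P_i$:
\begin{enumerate}
\item[(a)] $N-1$ tubes in $\Int U_0$, imposing $x_{i,n}=x_i$ for $2\le n\le N$;
\item[(b)] a tube in $\Int U_0$ along $x_l$, for each $l\ne i$;
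\item[(c$_j$)] a tube in $\Int U_j$ along each element of $\Gamma_j$, for $0\le j\le3$.
\end{enumerate}
We take the solid tubes to be thin and disjoint, with cores transverse to every $\partial U_j$.

Let $F^j=\bigcup F^j_i$ be the result of adding the tubes (a), (b) and (c$_0$), \dots, (c$_j$). Each $F_i^j\cap U_j$ is connected. Let $W_j$ be the complement in $\Int U_j$ of $F^j$ and of the solid tubes of type (c$_l$) with $l>j$. Then
\[
W_0\subset W_1\subset W_2\subset W_3=\Int U_3\setminus F^3 .
\]
The manifold $W_j$ is obtained from $\Int U_j\setminus F^j$ by deleting thin neighborhoods of arcs. So its inclusion into $\Int U_j\setminus F^j$ is an isomorphism on $\pi_1$ and is onto on $H_2$. Let $A_j\subset\pi_1(W_j)$ be the subgroup generated by $x_1,\dots,x_m$.

\begin{lemma}\label{lem:central}
The subgroup $A_j$ is central, and it is the kernel of $\pi_1(W_j)\to\pi_1(U_j)$. For $j\le2$, the image of $\pi_1(W_j)$ in $\pi_1(W_{j+1})$ is the abelian group $A_{j+1}$.
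\end{lemma}

\begin{proof}
By (T1), \eqref{eq:gens} and the tubes (a), the group $\pi_1(W_j)$ is generated by $\Gamma_j$ and $x_1,\dots,x_m$. The tubes (b) and (c$_j$) make each $x_i$ commute with all these generators. The kernel of $\pi_1(W_j)\to\pi_1(U_j)$ is normally generated by one meridian of each of the connected surfaces $F^j_i\cap U_j$. It is therefore $A_j$. The last assertion follows because $\pi_1(U_j)\to\pi_1(U_{j+1})$ is trivial.
\end{proof}

\subsection{Spheres in the complement}
We next move the standard spheres off the surfaces.

\begin{lemma}\label{lem:spheres}
There are classes $s_1,\dots,s_{2k}\in\pi_2(W_1)$ that are homologous in $U_1$ to the standard spheres.
\end{lemma}

\begin{proof}
A standard sphere lies in $U_0$. It has algebraic intersection zero with each $F^0_i$, since $F^0_i$ is homologous to $N$ copies of $S_i$. The surface $F^0_i\cap U_0$ is connected, so we can remove the intersections in pairs by tubing along it. Thus the class of the sphere in $H_2(U_0)$ comes from a class $z\in H_2(W_0)$.

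By Lemma \ref{lem:central}, the map $H_2(W_0)\to H_2(\pi_1(W_1))$ factors through $H_2(A_1)\cong\bigwedge^2A_1$. This group is generated by the elements $x_i\wedge x_l$ with $i\ne l$. Consider the circle in $F^0_i$ that runs once over the tube along $x_l$. The normal circle bundle over it is a torus in $W_0$. This torus represents $\pm x_i\wedge x_l$, and it bounds a solid torus in $U_0$.

Adding multiples of these tori to $z$, we may assume that $z$ maps to zero in $H_2(\pi_1(W_1))$, without changing its class in $H_2(U_0)$. The Hopf exact sequence
\[
\pi_2(W_1)\longrightarrow H_2(W_1)\longrightarrow H_2(\pi_1(W_1))
\]
then shows that $z$ is spherical in $W_1$.
\end{proof}

Represent the $s_u$ by generically immersed spheres in $W_1$. Their integer intersection matrix is $H$, but their equivariant intersection matrix need not be. To correct it, we add one last family of tubes to each of the $m$ surfaces:
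\begin{enumerate}
\item[(d)] $2k$ trivial tubes, in disjoint small balls in $\Int U_0$ that miss the spheres $s_u$ and all the other solid tubes.
\end{enumerate}
Let $F=\bigcup F_i$ be the result of adding these to $F^3$. Change each $W_j$ inside the small balls accordingly, and keep the notation. By (T2) the fundamental groups and the maps between them are unchanged, so Lemma \ref{lem:central} still holds.

\begin{lemma}\label{lem:hyperbolic}
There are classes $e_1,\dots,e_{2k}\in\pi_2(W_2)$ with $\lambda(e_u,e_v)=H_{uv}$ in $\Z[\pi_1(W_2)]$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Z[A_2]$, a central subring of $\Z[\pi_1(W_2)]$. Its augmentation ideal $I$ is generated by $x_1-1,\dots,x_m-1$.

The spheres $s_u$ lie in $W_1$. By Lemma \ref{lem:central}, their intersection numbers in $W_2$ lie in $\Lambda$, and each $\mu(s_u)$ has a representative $\mu_u\in\Lambda$. The augmentation $\operatorname{aug}$ takes $\lambda(s_u,s_v)$ to $H_{uv}$. Define a matrix $T$ with entries in $I$ by
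\[
T_{uv}=\begin{cases}\lambda(s_u,s_v)-H_{uv}&u<v,\\ \mu_u-\operatorname{aug}(\mu_u)&u=v,\\ 0&u>v.\end{cases}
\]
Since $H_{uu}=0$, equation \eqref{eq:wall} gives $e(s_u)=-2\operatorname{aug}(\mu_u)$. Hence for all $u$ and $v$,
\[
\lambda(s_u,s_v)=H_{uv}+T_{uv}+\overline{T_{vu}} .
\]
Write $T=\sum_i(x_i-1)T^i$, where the $T^i$ are matrices over $\Lambda$.

By (T2), the tubes (d) on $F_i$ provide classes $a^i_u,b^i_u\in\pi_2(W_2)$ for $1\le u\le2k$. After multiplying $b^i_u$ by a unit of $\Lambda$ if necessary, we have
\[
\lambda(a^i_u,a^i_u)=\lambda(b^i_u,b^i_u)=0,\qquad\lambda(b^i_u,a^i_u)=x_i-1 .
\]
Classes from different balls are orthogonal to each other and to all the $s_v$. Put
\[
e_u=s_u+\sum_{i=1}^m\Bigl(a^i_u-\sum_{w=1}^{2k}T^i_{uw}\,b^i_w\Bigr).
\]
Then
\[
\lambda(e_u,e_v)=\lambda(s_u,s_v)-\sum_iT^i_{uv}(x_i-1)-\sum_i\overline{T^i_{vu}(x_i-1)}=H_{uv}.\qedhere
\]
\end{proof}

\subsection{Removing the summands}

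\begin{proof}[Proof of Theorem \ref{thm:embed}]
By Lemmas \ref{lem:central} and \ref{lem:hyperbolic}, Proposition \ref{prop:DET} applies to $W_2\subset W_3$. So $\Int B_4\setminus F$ contains $k$ disjoint copies of $S^2\times S^2\setminus\Int B^4$. Replace each by a 4-ball.

This turns the block $B_4$ into a topological manifold $B'$ with boundary $S^3$ such that $B_4\cong B'\#k(S^2\times S^2)$. Hence $B'$ is simply connected and $H_2(B')=0$. By Freedman's theorem \cite{Fr}, $B'$ is homeomorphic to a 4-ball. Every homeomorphism of $S^3$ extends over the ball, so $(X_k\setminus\Int B_4)\cup B'$ is homeomorphic to $X$ rel boundary.

The replacements were made away from $F$. Thus the $F_i$ become disjoint, connected, locally flat surfaces in $X$, and $\partial F_i$ consists of $N$ parallel copies of $L_i$.

The surface $F_i$ was made from $N$ copies of $S_i$ by adding $N-1+t$ tubes, where
\[
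t=(m-1)+|\Gamma_0|+|\Gamma_1|+|\Gamma_2|+|\Gamma_3|+2k
\]
is independent of $N$. By Proposition \ref{prop:stable}(3),
\[
-\chi(F_i)=-N\chi(S_i)+2(N-1)+2t\le N\bigl(-\chi(\Sigma_i)+4r+2m+4\bigr)+2t .
\]
Take $C=2t$.
\end{proof}

\section{The topological rational slice genus}\label{sec:main}

We now apply Theorem \ref{thm:embed} to cables of high degree.

\begin{proof}[Proof of Theorem \ref{thm:links}]
Put $X=Y\times[0,1]$, and choose disjoint tubular neighborhoods of the $K_i$ in $Y\times\{1\}$. Consider two singular surfaces in $X$ whose boundaries lie in the neighborhoods of $K_i$ and $K_l$, with winding numbers $p_i$ and $p_l$. Their intersection number is $\pm p_ip_l\lk_\Q(K_i,K_l)$. It does not depend on the choice of surfaces, because closed classes can be pushed into $Y\times\{0\}$. So (2) implies (1).

Assume (1), and fix $\varepsilon>0$. Let $\pi_1(Y)$ be generated by $r$ elements, and put $c=4r+2m+4$. Let $\gamma_i\in\pi_1(Y)$ represent $K_i$. Choose a common multiple $d$ of the orders of the $K_i$ in $H_1(Y;\Z)$, large enough that
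\begin{equation}\label{eq:d}
\frac{2\cl(\gamma_i^d)+c}{2d}<\scl(K_i)+\frac\varepsilon2\qquad\text{for all }i.
\end{equation}
Let $L_i$ be the $(d,1)$ cable of $K_i$ with respect to any framing. It is a closed $d$-braid about $K_i$, freely homotopic to $\gamma_i^d$. So it bounds a connected singular surface $\Sigma_i$ of genus $\cl(\gamma_i^d)$ in $X$. By (1), these surfaces have pairwise intersection number zero.

Theorem \ref{thm:embed} gives a constant $C$ and, for each $N$, disjoint connected locally flat surfaces $F_i$ with
\[
\chi^-(F_i)\le N\bigl(2\cl(\gamma_i^d)+c\bigr)+C .
\]
The boundary of $F_i$ consists of $N$ parallel copies of $L_i$. We may take these so close to $L_i$ that they form a closed braid of index $Nd$ in the neighborhood $K_i\times D^2$.

Attach a collar $Y\times[1,2]$ to $X$. Extend $F_i$ across the collar by placing at level $s$ the braid scaled by $2-s$ in the $D^2$ factor. The extension is an embedding for $s<2$. At $s=2$ it is an orientation preserving covering of $K_i$ of degree $Nd$. After rescaling the interval we have disjoint locally flat rational slice surfaces of degree $Nd$. By \eqref{eq:d},
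\[
\frac{\chi^-(F_i)}{2Nd}<\scl(K_i)+\frac\varepsilon2+\frac{C}{2Nd}.
\]
The last term is less than $\varepsilon/2$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $m=1$ of Theorem \ref{thm:links} gives $\|K\|^{\tp}_{Y\times[0,1]}\le\scl(K)$. The opposite inequality is the first one in \eqref{eq:chain}.
\end{proof}

\begin{remark}\label{rem:general}
For $m=1$ the argument does not use the product structure. Let $X$ be any compact, connected, oriented, smooth 4-manifold, and let $K\subset\partial X$ be a knot of finite order in $H_1(X;\Z)$. Then $\|K\|^{\tp}_X$ is the stable commutator length of $K$ in $\pi_1(X)$.
\end{remark}

\section{Applications}\label{sec:apps}

\subsection{Floer simple knots}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
Stable commutator length vanishes on amenable groups \cite[Chapter 2]{Ca}. So the first statement follows from Theorem \ref{thm:main}.

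Let $K$ be the simple knot of order two in $Y=L(2n,1)$. Its rational genus is attained by a surface of degree two. This surface closes up along $K$ to an embedded non-orientable surface with the same Euler characteristic; see \cite{NW}. By Bredon and Wood \cite{BW}, that surface has at least $n$ crosscaps. Hence $\|K\|_Y\ge(n-2)/4$. Since $K$ is Floer simple, $\|K\|_{Y\times[0,1]}=\|K\|_Y$ by \cite{HR}.
\end{proof}

For these knots Hedden and Raoux's bound $\tau_{\max}-\tau_{\min}\le2\|K\|_{Y\times[0,1]}+1$ is an equality. They show that the bound holds for PL surfaces as well. For locally flat surfaces it fails by an arbitrarily large amount.

\subsection{The topological Turaev function}

\begin{proof}[Proof of Corollary \ref{cor:turaev}]
Every conjugacy class in $\pi_1(Y)$ is represented by a knot, so the formula follows from Theorem \ref{thm:main}.

Calegari and Fujiwara \cite{CF} prove that for a word-hyperbolic group there is $\delta>0$ such that $\scl(\gamma)\ge\delta$ unless some positive power of $\gamma$ is conjugate to its inverse. In the fundamental group of a closed hyperbolic 3-manifold, only the identity has such a power. This proves the second statement.
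\end{proof}

Thus $\Theta^{\tp}_{Y\times[0,1]}$ vanishes identically when $Y$ is spherical. When $Y$ is hyperbolic, it is positive on every non-zero torsion class.

\subsection{Rationality}

\begin{proof}[Proof of Corollary \ref{cor:values}]
Stable commutator length in a free group is rational and computable \cite{Ca2}. With Theorem \ref{thm:main}, this proves the first statement.

Zhuang \cite{Zh} constructed a finitely presented group containing an element of transcendental stable commutator length. Let $X$ be a 4-manifold with this fundamental group, built from handles of index at most two. Then $\pi_1(\partial X)\to\pi_1(X)$ is onto, so the element is represented by a knot in $\partial X$. Apply Remark \ref{rem:general}.
\end{proof}

\subsection{Cobordisms between homotopic knots}

\begin{proof}[Proof of Corollary \ref{cor:cobordism}]
The $(d,1)$ cables of $K\times\{1\}$ and $J\times\{0\}$ cobound a singular annulus in $Y\times[0,1]$. Apply Theorem \ref{thm:embed} to it, with $m=1$. We obtain a connected locally flat cobordism $F$ between closed braids of index $p=Nd$, with
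\[
\frac{-\chi(F)}{p}\le\frac{4r+6}{d}+\frac{C}{Nd}.
\]
Choose $d$ large, and then $N$ large.
\end{proof}

Our proof gives no rate of convergence, since $C$ depends on $d$ in an uncontrolled way. For $K\subset S^3$, the $(p,1)$ cables have bounded topological slice genus \cite{FMP}. We do not know whether this sharper statement extends to other 3-manifolds.

\begin{ques}
Let $K\subset Y$ be a null-homologous knot representing $\gamma\in\pi_1(Y)$. Is there a constant $C$ such that, for every $p$, the knot $K$ has a connected locally flat rational slice surface $F$ of degree $p$ with $-\chi(F)\le2\cl(\gamma^p)+C$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Bo} J. Boyle, \emph{Classifying 1-handles attached to knotted surfaces}, Trans. Amer. Math. Soc. \textbf{306} (1988).

\bibitem{BW} G. Bredon and J. Wood, \emph{Non-orientable surfaces in orientable 3-manifolds}, Invent. Math. \textbf{7} (1969).

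\bibitem{Ca} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{Ca2} D. Calegari, \emph{Stable commutator length is rational in free groups}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{CF} D. Calegari and K. Fujiwara, \emph{Stable commutator length in word-hyperbolic groups}, Groups Geom. Dyn. \textbf{4} (2010).

\bibitem{CG} D. Calegari and C. Gordon, \emph{Knots with small rational genus}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{ChP} J. C. Cha and M. Powell, \emph{Casson towers and slice links}, Invent. Math. \textbf{205} (2016); arXiv:1411.1621.

\bibitem{CoP} A. Conway and M. Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. \textbf{27} (2023); arXiv:2009.13461.

\bibitem{FMP} P. Feller, A. N. Miller and J. Pinz\'on-Caicedo, \emph{The topological slice genus of satellite knots}, Algebr. Geom. Topol. \textbf{22} (2022); arXiv:1908.03760.

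\bibitem{Fr} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{FT} M. Freedman and P. Teichner, \emph{4-manifold topology I: Subexponential groups}, Invent. Math. \textbf{122} (1995).

\bibitem{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem{HR} M. Hedden and K. Raoux, \emph{A 4-dimensional rational genus bound}, arXiv:2308.16853.

\bibitem{LW} R. Lee and D. Wilczy\'nski, \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. \textbf{119} (1997).

\bibitem{Mc} D. McCoy, \emph{Null-homologous twisting and the algebraic genus}, 2019--20 MATRIX Annals, Springer, 2021.

\bibitem{NW} Y. Ni and Z. Wu, \emph{Heegaard Floer correction terms and rational genus bounds}, Adv. Math. \textbf{267} (2014).

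\bibitem{No} R. A. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. \textbf{7} (1969).

\bibitem{O} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, 2026, github.com/openai/math.

\bibitem{PWY} J. Park, Z. Wu and J. Yang, \emph{Local knots, $\nu^+$-sharp knots, and rational slice genus}, arXiv:2603.18619.

\bibitem{PRT} M. Powell, A. Ray and P. Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem{Tu} V. Turaev, \emph{A function on the homology of 3-manifolds}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem{WY} Z. Wu and J. Yang, \emph{Rational genus and Heegaard Floer homology}, preprint, 2023.

\bibitem{Zh} D. Zhuang, \emph{Irrational stable commutator length in finitely presented groups}, J. Mod. Dyn. \textbf{2} (2008).

\end{thebibliography}

\end{document}
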